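\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{algorithm}{Algorithm}[section]
\newtheorem{proposition}{Proposition}[section]
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal G}

\begin{document}
\title{A Nearly Linear Time Correction Scheme for Eigenvalue Problems
on Planar and Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a correction scheme which computes the $k$ lowest eigenpairs of
a weighted planar graph with $n$ vertices in $O(kn+k^3)$ operations, up
to logarithmic factors. The accuracy and the weights enter only through
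these factors. No spectral gap and no coarse mesh are assumed. The result
holds for all graphs excluding a fixed minor, and for monotone finite
element discretizations of two-dimensional elliptic operators with
arbitrary contrast. It rests on a structure theorem: on such graphs, a
shifted stiffness matrix with $k$ negative eigenvalues is preconditioned,
up to nearly $k$ outliers, by a positive definite matrix which differs
from it only on the diagonal. On a grid with two layers, in contrast, the
second eigenvalue is at least as hard to compute as the norm of a dense
matrix with a comparable number of entries.
\end{abstract}

\section{Introduction}
The aim of this paper is to show that, in two dimensions, a low eigenpair
of a monotone discretization costs only a polylogarithmic factor more
than a source problem, whatever the coefficients are. Reducing eigenvalue
problems to source problems is the goal of the two-grid method of Xu and
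Zhou \cite{XuZhou} and of the multi-level correction scheme of Lin and
Xie \cite{LinXie}. These methods and their successors
\cite{Xie,LiangXu} need a coarse space which already approximates the
low eigenfunctions. Rough coefficients can be treated with adapted coarse
spaces \cite{MP,XZO}, whose bounds depend on the contrast. The rates of
preconditioned eigensolvers depend on a spectral gap \cite{ShaoChen}.

The source problem is free of such restrictions. Diagonally dominant
systems can be solved in nearly linear time for all weights, by the
theorem of Spielman and Teng \cite{ST}; see \cite{BHV} for finite
elements. The same is true of the first eigenpair, because its
eigenvector is positive \cite{AJSS}. From the second eigenpair on, the
known bounds are weaker. The algorithm of \cite{ST} for the second
eigenvalue of a graph has a cost polynomial in $1/\eps$, where $\eps$ is
the accuracy. For planar graphs one obtains $\log(1/\eps)$ by factoring
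shifted matrices with nested dissection \cite{LRT,AY}. This costs
$n^{3/2}$, or $n^{\omega/2}$ with fast matrix multiplication, and the
recent bound $\omega\le9/4$ \cite{OpenAI} gives $n^{9/8+o(1)}$. We know
of no earlier nearly linear bound at high accuracy, even for the second
eigenvalue of a planar graph.

The difficulty is that a large part of the spectrum may lie just above
the wanted eigenvalue. A star with slightly perturbed weights is an
example, and many inclusions weakly attached to one conductor behave in
the same way. No small coarse space contains all these modes. We
therefore correct the \emph{source problem}, until it accounts for nearly
all of them.

To illustrate the idea, consider the problem
\begin{equation}\label{model}
-\nabla\cdot(\alpha\nabla u)=\lambda\varrho u\ \text{ in }
\Omega\subset\mathbb R^2,\qquad u=0\ \text{ on }\partial\Omega,
\end{equation}
discretized by linear elements on a non-obtuse mesh with $n$ unknowns.
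Let $A$ and $M$ be the stiffness and mass matrices, and let
$H=A-\sigma M$ have at most $k$ negative eigenvalues. The method runs as
follows (see Sections 3 and 4).
\begin{enumerate}
\item Choose a diagonal matrix $W$ so large that $B=H+W$ is positive
definite. Source problems with $B$ can be solved in nearly linear time.
\item Repeat the following correction polylogarithmically many times.
\begin{itemize}
\item Solve source problems with random loads, to see where the modes
badly preconditioned by $B$ live.
\item Find a set $\Gamma$ of nodes on which few of these modes live, and
outside which $H$ is essentially nonnegative.
\item Move a part of $W$ to $\Gamma$.
\end{itemize}
\item Treat the modes which remain, about $k$ of them, by a small dense
problem.
\end{enumerate}
Write $\tO$ for a bound up to logarithmic factors. We prove that at the
end only $\tO(k)$ modes are badly preconditioned (Theorem
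\ref{structure}). Consequently the number of eigenvalues below $\sigma$
can be found, and indefinite systems with $H$ can be solved, in
\[
\tO(kn+k^3)
\]
operations (Theorem \ref{solver}). The same bound holds for computing all
of the $k$ lowest eigenpairs (Theorem \ref{eigen}). For $k\le\sqrt n$
this is the size of the output, up to logarithms. The proofs use only the
signs of the matrix entries and the fact that the graph excludes a minor.

Theorem \ref{structure} is in the spirit of the multiplicity bounds of
Cheng \cite{Cheng} and Colin de Verdi\`ere \cite{CdV}, although we do not
use them. Partitioning a minor-free graph by means of a spectral
embedding is an idea from \cite{LOT}; see also \cite{KLPT}. Potentials
built from high matrix powers are used in spectral sparsification
\cite{LeeSun}. The Birman--Schwinger operator and the sweeping of a
measure onto a set (balayage) are classical.

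The paper is arranged as follows. Section 2 fixes the discrete problem
and collects known results. Section 3 describes one correction step.
Section 4 iterates it and derives the main theorems. Section 5 applies
them to elliptic problems and explains the obstruction in three
dimensions. The last section contains some remarks.

\section{The discrete eigenvalue problem}
For a symmetric matrix $X$ we write $X(f,g)=f^TXg$ and $X(f)=X(f,f)$,
and $\ind X$ is the number of its negative eigenvalues. The symbol
$\preceq$ denotes the order of quadratic forms, while $\le$ between
vectors or matrices is meant entrywise. The norms $|\cdot|$ and
$\|\cdot\|$ are Euclidean and spectral. The principal submatrix on an
index set $R$ is $X_R$, and the entries of a diagonal matrix $W$ are
$W_u$. A \emph{Z-matrix} is a symmetric matrix whose off-diagonal entries
are nonpositive.

Fix an integer $r$. Throughout, $\G$ is a graph on $n$ vertices with no
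$K_r$ minor; for planar graphs $r=5$. Constants, including those hidden
in $O$ and $\lesssim$, depend only on $r$. We consider
\begin{equation}\label{pencil}
Au=\lambda Mu,\qquad 0\preceq A\preceq I,\qquad
\kappa^{-1}I\preceq M\preceq I,
\end{equation}
where $A$ is a Z-matrix, $M\ge0$ is symmetric, and the off-diagonal
entries of both are supported on the edges of $\G$. The eigenvalues are
$\lambda_1\le\dots\le\lambda_n$. Note that $A-\sigma M$ is a Z-matrix
for every $\sigma\ge0$. Our algorithms are randomized. We count
operations on real numbers, including the drawing of random numbers.

A positive definite Z-matrix has an entrywise nonnegative inverse. If $X$
is a Z-matrix and $\varphi>0$ is a vector, then, with $\varphi g$ the
entrywise product,
\begin{equation}\label{ground}
X(\varphi g)=\sum_{u<v}(-X_{uv})\varphi_u\varphi_v(g_u-g_v)^2
+\sum_u\varphi_u(X\varphi)_ug_u^2 .
\end{equation}
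In particular $X\varphi\ge0$ implies $X\succeq0$.

\begin{proposition}\label{tools}
The following results are known.

\noindent(i) \cite{ST} A positive definite, diagonally dominant system
with $m$ nonzero entries can be solved to relative error $\delta$ in the
energy norm, with failure probability $\delta$, in
$m\log^{O(1)}(m/\delta)$ operations.

\noindent(ii) \cite{Mader,AST} A graph on $\nu$ vertices with no $K_r$
minor has $O(\nu)$ edges. In $O(\nu^{3/2})$ operations one finds
$O(\sqrt\nu)$ vertices whose removal leaves components with at most
$2\nu/3$ vertices.

\noindent(iii) \cite{MPVX} In a graph with edge lengths, draw independent
exponential variables $\delta_v$ of mean $1/\beta$, and assign each
vertex $u$ to the centre $v$ minimizing $\dist(u,v)-\delta_v$. This takes
one shortest path computation. The resulting clusters are connected and
have radius at most $\max\delta_v$. A given ball of radius $\rho$ meets
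more than $j$ clusters with probability at most $(1-e^{-2\beta\rho})^j$.

\noindent(iv) \cite{Achlioptas} A scaled random sign matrix with
$O(\log(n/\delta))$ columns preserves all distances among $n+1$ given
points within the factors $1\pm\frac13$, with probability $1-\delta$.

\noindent(v) \cite{Tropp} Let $X_u$ be independent centred symmetric
matrices of order $n$ with $\|X_u\|\le L$ and
$\|\sum\mathbb EX_u^2\|\le v$. Then $\|\sum X_u\|\ge t$ with probability
at most $2n\exp(-t^2/(2v+2Lt/3))$.

\noindent(vi) \cite{Cohen} There is a random
$n\times O(k\log(2k/\delta))$ matrix $\Xi$, with entries bounded by $1$
and $O(\log(2k/\delta))$ nonzeros per row, such that for a given
$k$-dimensional subspace, with probability $1-\delta$, all its vectors
satisfy $|\Xi^Tf|\ge|f|/2$.

\noindent(vii) (Minami's estimate, \cite[Corollary 2.4]{CGK}) Let $X$ be
symmetric of order $n$, and add independent variables, uniform in
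$[0,\rho]$, to its diagonal. The result has two or more eigenvalues in a
given interval of length $\ell$ with probability at most
$(n\ell/\rho)^2$.

\noindent(viii) \cite{BGKS,Shah} A dense symmetric matrix of order $\nu$
can be diagonalized with backward error and failure probability $\delta$
in $\nu^3\log^{O(1)}(2\nu/\delta)$ operations.
\end{proposition}

The next lemma is essentially in \cite{DS,AJSS}. We include the short
argument.

\begin{lemma}\label{source}
Let $X$ be a Z-matrix with $\|X\|\le1/\delta$, whose order and number of
nonzeros are at most $m$. With $m\log^{O(1)}(2m/\delta)$ operations and
failure probability $\delta$ one can do the following.

\noindent(a) Report correctly either that $X+\delta I\succeq0$ or that
$X$ has a negative eigenvalue.

\noindent(b) If $X\succeq\delta I$, solve $Xx=b$ with error at most
$\delta|b|$.
\end{lemma}
\begin{proof}
Start with $\alpha=2m/\delta$ and $\varphi=\mathbf1$. Suppose that
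$\varphi>0$ and $(X+\alpha I)\varphi>0$. Then
$\diag(\varphi)(X+\alpha I)\diag(\varphi)$ is strictly diagonally
dominant, so Proposition \ref{tools}(i) solves systems with $X+\alpha I$.
If $X\succeq0$, this matrix preconditions $X+\frac\alpha2I$ with
condition number $2$. Logarithmically many Richardson steps then give
$\varphi'$ with $|(X+\frac\alpha2I)\varphi'-\mathbf1|\le\frac12$, and
necessarily $\varphi'>0$. If the computed $\varphi'$ violates either
inequality, report a negative eigenvalue. Otherwise halve $\alpha$ and
continue with $\varphi'$, until $\alpha\le\delta$. This proves (a), by
\eqref{ground}. In case (b) the last matrix $X+\alpha I$ preconditions
$X$ with condition number $2$.
\end{proof}

\section{One correction step}
In this section $H$ is a Z-matrix supported on $\G$ such that
\begin{equation}\label{H}
\|H\|\le1,\qquad\|H^{-1}\|\le1/\gamma,\qquad 0<\gamma\le\tfrac12 .
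\end{equation}
We are also given an integer $1\le k\le n$ and $0<\eps\le\frac12$. Set
\[
q=2\lceil\log_2(n/(\gamma\eps))\rceil\ge4,\qquad\theta=\gamma/n .
\]
The notation $\tO$ hides powers of $q$. Every random choice below fails
with probability at most $2^{-cq}$, where $c$ can be made as large as we
like by adjusting constants. There are $2^{O(q)}$ such choices, and we
argue on the event that none of them fails.

A diagonal matrix $W$ is called \emph{admissible} if
\begin{equation}\label{adm}
2q\theta\le W_u\le3q/\theta\ \text{ for all }u,\qquad
H+W/q\succeq\theta I .
\end{equation}
These matrices form a convex set containing $2qI$. For admissible $W$ put
\[
B=H+W,\qquad G=B^{-1},\qquad K=W^{1/2}GW^{1/2},\qquad T=T(W)=\tr K^q .
\]
Since $B\succeq(1-1/q)W+\theta I$, the eigenvalues $x_j$ of $K$ satisfy
\begin{equation}\label{xj}
0<x_j\le q/(q-1),\qquad x_j^{q-1}\le e,\qquad x_j^q\le4 .
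\end{equation}
The eigenvalues of $B^{-1}H$ are $1-x_j$. Thus $T$ is a smoothed count of
the badly preconditioned modes, and our aim is to make it small. Let
$F=W^{-1/2}K^{q/2}=(GW)^{q/2}W^{-1/2}$, with rows $F_u$. Then
\begin{equation}\label{F}
F^TWF=K^q,\qquad F^TBF=K^{q-1},\qquad FF^T=(GW)^{q-1}G .
\end{equation}
For diagonal $X$ we write $\langle X\rangle=\sum_uX_u|F_u|^2$, so that
$\langle W\rangle=T$.

By Lemma \ref{source} we compute a vector $\varphi$ for which all entries
of $(H+W/q)\varphi$ lie in $[\frac12,2]$. Then
$2^{-O(q)}\le\varphi_u\le2^{O(q)}$, and
\begin{equation}\label{phi}
B\varphi\ge\tfrac12W\varphi>0 .
\end{equation}

We need three lemmas. The first one moves $W$ onto a set of vertices.

\begin{lemma}\label{sweep}
Let $\Gamma$ be a set of vertices whose complement $R$ satisfies
$H_R+W_R/(8q)\succeq0$. Let $E$ be the matrix of harmonic extension from
$\Gamma$: the vector $h=Ef_\Gamma$ equals $f$ on $\Gamma$, and $Bh=0$ on
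$R$. Define the diagonal matrix $D$ by $D_z=(E^TW\varphi)_z/\varphi_z$
for $z\in\Gamma$, and $D_u=0$ for $u\in R$. Then
\[
0\preceq D\preceq2B,\qquad H+\frac1q\Big(\frac W4+8q^2D\Big)\succeq0 .
\]
\end{lemma}
\begin{proof}
Since $B_R^{-1}\ge0$, we have $E\ge0$, and the Schur complement
$S=E^TBE$ is a Z-matrix. The columns of $E^TB$ indexed by $R$ vanish.
Hence \eqref{phi} gives
\[
S\varphi_\Gamma=E^TB\varphi\ge\tfrac12E^TW\varphi
=\tfrac12D_\Gamma\varphi_\Gamma .
\]
By \eqref{ground}, $D(f)\le2S(f_\Gamma)\le2B(f)$. This is the first
assertion.

The vector $\varphi-E\varphi_\Gamma$ vanishes on $\Gamma$, and its image
under $B$ is nonnegative on $R$. Therefore $E\varphi_\Gamma\le\varphi$.
For $h=Ef_\Gamma$ the Cauchy--Schwarz inequality now gives
$h_u^2\le\varphi_u\sum_zE_{uz}f_z^2/\varphi_z$, and so $W(h)\le D(f)$.

Put $f_0=f-h$ and $\eta=1/(8q)$. Then $f_0$ is supported in $R$, so that
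$B(f_0,h)=0$ and $H(f_0)\ge-\eta W(f_0)$. Using $H=B-W$, we find
\begin{align*}
H(f)&\ge-\eta W(f_0)-2W(f_0,h)-W(h)\\
&=-\eta W(f)-2(1-\eta)W(f,h)+(1-\eta)W(h)\\
&\ge-2\eta W(f)-\eta^{-1}W(h)\ \ge\ -2\eta W(f)-\eta^{-1}D(f).\qedhere
\end{align*}
\end{proof}

We want to choose $\Gamma$ so that $\langle D\rangle$ is small. The
second lemma bounds this quantity by a sum of costs which can be computed
before $\Gamma$ is chosen.

\begin{lemma}\label{costs}
In $\tO(n)$ operations one can compute the following.

\noindent(a) Numbers $t_u\ge(K^q)_{uu}$, with $t_u\ge2^{-O(q)}$, whose
sum $\widetilde T$ satisfies $T\le\widetilde T\le16(T+2)$.

\noindent(b) A partition of $\G$ into connected clusters $C$, with costs
$0\le c(C)\le32$, such that $\sum_Cc(C)\lesssim q^3(T+1)$ and
\[
\sum_{u\in C}D_u|F_u|^2\le c(C)
\quad\text{for every diagonal $D$ with }0\preceq D\preceq2B .
\]
\end{lemma}
\begin{proof}
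Put $b_{uv}=-H_{uv}\varphi_u\varphi_v\ge0$ on the edges and
$b_u=\varphi_u(B\varphi)_u>0$ on the vertices. For a vector-valued
function $g$ on the vertices, let
\[
\mathcal E(g)=\sum_{uv}b_{uv}|g_u-g_v|^2+\sum_ub_u|g_u|^2 .
\]
By \eqref{ground}, this is the sum of $B(\varphi g^i)$ over the
coordinates $g^i$ of $g$. Define $\tau\ge2^{-O(q)}$ by
$\tau^{-2}=\sum b_{uv}+\sum b_u$, and set
$g_u=(F_u/\varphi_u,\tau)\in\mathbb R^{n+1}$. Separate the $x_j$ below
and above $\frac12$, and use \eqref{F} and \eqref{xj}. This gives
\begin{equation}\label{energy}
\mathcal E(g)\le\tr K^{q-1}+1\le2T+2,\qquad
\mathcal E(g\cdot\zeta)\le e+1\le4\quad\text{for }|\zeta|=1 .
\end{equation}

Let $\Pi$ be the matrix of Proposition \ref{tools}(iv), with $O(q)$
columns. By $O(q^2)$ source solves we compute all $F_u\Pi/\varphi_u$ to
within $\tau/100$. Append the coordinate $\tau$ and call the result
$y_u$. As $|g_u|\ge\tau$, we have for all $u,v$
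\begin{equation}\label{sketch}
\begin{gathered}
\tfrac12|g_u|\le|y_u|\le2|g_u|,\\
|g_u-g_v|\le2|y_u-y_v|+\tau/10,\qquad|y_u-y_v|\le2|g_u-g_v|+\tau/10 .
\end{gathered}
\end{equation}
Hence $\mathcal E(y)\lesssim T+1$. Set $t_u=4W_u\varphi_u^2|y_u|^2$. We
have $(K^q)_{uu}=W_u|F_u|^2$ and
$\tau^2W(\varphi)\le2\tau^2B(\varphi)\le2$, so (a) follows.

Give the edge $uv$ the length $|y_u-y_v|/\min(|y_u|,|y_v|)$. Apply
Proposition \ref{tools}(iii) with $\beta$ a large multiple of $q$ and
$\rho=1/(4\beta)$. All clusters then have radius at most $1/20$, and each
vertex lies in $O(q)$ of the neighbourhoods
$N(C)=\{u:\dist(u,C)<\rho\}$. Truncated shortest path searches find all
$N(C)$ in $\tO(n)$ operations. Define
\[
c(C)=\min\Big\{32,\ 8(1+\rho^{-1})^2\sum_{u\in N(C)}
\Big(b_u|y_u|^2+\sum_vb_{uv}|y_u-y_v|^2\Big)\Big\}.
\]
Then $\sum c(C)\lesssim q^3\mathcal E(y)\lesssim q^3(T+1)$. It remains to
bound $\sum_{u\in C}D_u\varphi_u^2|g_u|^2$ by both terms in the minimum.

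Let $o$ be the centre of $C$, and let $u\in C$. Induction along a
shortest path gives $|y_u-y_o|\le(e^{1/20}-1)|y_o|$. By \eqref{sketch},
$|g_u-g_o|\le|g_o|/3$. So $|g_u|\le2\,g_u\cdot\zeta$ with
$\zeta=g_o/|g_o|$. From $D\preceq2B$ and \eqref{energy} we obtain
\[
\sum_{u\in C}D_u\varphi_u^2|g_u|^2\le8\,\mathcal E(g\cdot\zeta)\le32 .
\]
Next let $\chi_u=\max\{0,1-\dist(u,C)/\rho\}$. On an edge $uv$ with
$|y_u|\le|y_v|$,
\[
|\chi_uy_u-\chi_vy_v|\le|\chi_u-\chi_v||y_u|+|y_u-y_v|
\le(1+\rho^{-1})|y_u-y_v| ,
\]
and the left side vanishes unless $u$ or $v$ is in $N(C)$. Since
$\chi=1$ on $C$, we have
$\sum_{u\in C}D_u\varphi_u^2|g_u|^2\le8\,\mathcal E(\chi y)$. This is at
most the second term in the minimum.
\end{proof}

The third lemma finds $\Gamma$. It is the place where the excluded minor
and the bound on $\ind H$ are combined.

\begin{lemma}\label{cut}
Let $\G$ be partitioned into connected clusters with nonnegative costs,
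each at most $t$ and with sum $\bar c$. In $\tO(n+(\bar c/t)^{3/2})$
operations one can either report correctly that $\ind H>k$, or find a
union $\Gamma$ of clusters whose complement $R$ satisfies
$H_R+\frac\theta4I\succeq0$, and
\[
\sum_{C\subset\Gamma}c(C)\lesssim q\big(\sqrt{k\bar ct}+kt\big).
\]
\end{lemma}
\begin{proof}
Starting from an unused cluster, grow a connected group of unused
clusters until its cost reaches $t$ or it has no unused neighbour. Call
the group \emph{large} in the first case and \emph{small} in the second.
Repeat until all clusters are used, and contract the groups. We obtain a
minor $\G_1$ of $\G$. Its vertices cost at most $2t$, at most $\bar c/t$
of them are large, and no two small ones are adjacent.

Let $J$ initially be the subgraph of $\G_1$ on the large vertices. Go
through the small vertices one by one. If a small vertex has two
neighbours which are not adjacent in $J$, join them in $J$, and
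\emph{mark} the small vertex with this new edge. The graph $J$ is always
a minor of $\G$. Hence it suffices to inspect $r$ neighbours of each
small vertex, and only $O(\bar c/t)$ vertices are marked. The large and
the marked vertices form the \emph{core}, of size $\nu=O(\bar c/t)$. The
neighbours of an unmarked small vertex form a clique in $J$.

We delete vertices from $\G_1$ under the following rule: when a marked
vertex is deleted, so are both ends of its edge. Any two surviving
neighbours of an unmarked small vertex are then adjacent, or are joined
through a surviving marked vertex. Consequently, in every component of
the surviving graph, the core vertices induce a connected subgraph.

The deletions are made in rounds. In each round we apply Lemma
\ref{source}(a), with $\delta=\theta/4$, to the principal submatrix of
$H$ belonging to each new component. A component is \emph{bad} if a
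negative eigenvalue is reported. The other components are never touched
again. Different components are not adjacent, so if more than $k$ are
bad, we report $\ind H>k$. A bad component without core vertices is a
single small vertex, and we delete it. From any other bad component, with
$\nu_i$ core vertices, we delete the separator of Proposition
\ref{tools}(ii) for its core, and apply the rule. Each resulting
component has at most $2\nu_i/3$ core vertices.

After $O(\log(2n))$ rounds no bad component is left. One round deletes
$O(k+\sum_i\sqrt{\nu_i})=O(k+\sqrt{k\nu})$ vertices of $\G_1$ and takes
$\tO(n+\nu^{3/2})$ operations. Let $\Gamma$ be the union of the deleted
groups. Then $H_R$ is block diagonal, and every block has passed the
test.
\end{proof}

We can now define the correction. Below, $C_0$ is a sufficiently large
constant and $s=10^{-5}q^{-5}$.

\begin{algorithm}\label{step}
One Correction Step
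\begin{enumerate}
\item Given an admissible $W$, compute $\varphi$, $\widetilde T$, the
clusters and their costs by Lemma \ref{costs}. If
$\widetilde T\le C_0kq^9$, accept $W$ and stop.
\item Apply Lemma \ref{cut} with $t=32\widetilde T/(C_0kq^9)$ to obtain
$\Gamma$. Stop if it reports $\ind H>k$.
\item By one source solve with $B_R$, compute a diagonal $\widetilde D$
with $D_u\le\widetilde D_u\le D_u+\theta/(8q)$, where $D$ is as in Lemma
\ref{sweep}. Set
\[
W'_u=\min\Big\{\frac{W_u}4+8q^2\widetilde D_u,\ \frac{2q}\theta\Big\}
+2q\theta .
\]
\end{enumerate}
Define ${\it Correction}(W)=(1-s)W+sW'$.
\end{algorithm}

\begin{theorem}\label{onestep}
Algorithm \ref{step} takes $\tO(n+k^{3/2})$ operations. If it does not
stop early, then $W'$ is admissible and
\begin{equation}\label{width}
-2B\preceq W'-W\preceq17q^2B .
\end{equation}
If moreover $\ind H\le k$, then $\langle W'\rangle\le T/2$.
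\end{theorem}
\begin{proof}
After step 1 we have $\widetilde T>C_0kq^9$, and hence
$T\le\widetilde T\le32T$. Thus $t\ge32$, $\bar c\lesssim q^3T$ and
$\bar c/t\lesssim kq^{12}$. This gives the operation count.

Since $W_u/(8q)\ge\theta/4$, Lemma \ref{sweep} applies to $\Gamma$. So
$H+X\succeq0$ for $X=(W/4+8q^2\widetilde D)/q$. Write $f=f_1+f_2$, where
$f_2$ is the part of $f$ on which $X_u>2/\theta$. Then
\begin{align*}
\big(H+\min\{X,2/\theta\}\big)(f)
&=(H+X)(f_1)+2H(f_1,f_2)+H(f_2)+\tfrac2\theta|f_2|^2\\
&\ge-\theta|f_1|^2-\tfrac1\theta|f_2|^2-|f_2|^2+\t\frac2\theta|f_2|^2
\ge-\theta|f|^2 .
\end{align*}
Therefore $H+W'/q\succeq\theta I$, and $W'$ is admissible. Furthermore
\begin{equation}\label{Wprime}
0\preceq W'\preceq\tfrac14W+8q^2D+3q\theta I .
\end{equation}
Together with $W\preceq2B$, $D\preceq2B$ and $\theta I\preceq B$, this
proves \eqref{width}.

Now let $\ind H\le k$. By Lemmas \ref{costs} and \ref{cut},
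\[
\langle D\rangle\le\sum_{C\subset\Gamma}c(C)
\lesssim q\big(\sqrt{kq^3Tt}+kt\big)\lesssim C_0^{-1/2}q^{-2}T .
\]
Hence $8q^2\langle D\rangle\le T/8$ when $C_0$ is large. Since
$B\succeq H$, all but $k$ eigenvalues of $B$ are at least $\gamma$, and
the others are at least $\theta$. By \eqref{F} and \eqref{xj},
$FF^T\preceq eG$. So
\[
\langle3q\theta I\rangle\le3eq\theta\,(k/\theta+n/\gamma)\le17qk\le T/8 .
\]
The last assertion follows from \eqref{Wprime}.
\end{proof}

\section{Multi-step correction scheme}
We now repeat the correction. The number $T$ need not decrease at each
step, and progress is measured by a logarithmic potential. Let $C_1$ be a
sufficiently large constant.

\begin{algorithm}\label{scheme}
Multi-step Correction Scheme
\begin{enumerate}
\item Set $W=2qI$.
\item Do at most $C_1q^7$ times: $W\leftarrow{\it Correction}(W)$. If
Algorithm \ref{step} accepts $W$ or reports $\ind H>k$, return this
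result.
\item If the loop ends without a result, report $\ind H>k$.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{structure}
Let $H$ be a Z-matrix satisfying \eqref{H}, whose graph has no $K_r$
minor. With probability at least $1-\eps$, Algorithm \ref{scheme} takes
$\tO(n+k^{3/2})$ operations and either reports correctly that
$\ind H>k$, or returns an admissible $W$ with $T(W)\le C_0kq^9$. In the
latter case $B=H+W$ is a positive definite Z-matrix, and all but
$O(kq^9)$ eigenvalues of $B^{-1}H$ lie in $[1/q,1]$.
\end{theorem}
\begin{proof}
All iterates are admissible, by Theorem \ref{onestep} and convexity. The
last assertion holds because each $x_j\ge1-1/q$ contributes at least
$\frac14$ to $T$. It remains to show that $\ind H\le k$ implies
acceptance within $O(q^7)$ steps. Define
\[
\Phi(W)=\log\frac{\det B}{|\det H|}-\sum_{i=1}^{q-1}\frac{\tr(GW)^i}i
=\sum_jf(x_j),\qquad
f(x)=-\log|1-x|-\sum_{i=1}^{q-1}\frac{x^i}i .
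\]
The numbers $1-x_j$ are the eigenvalues of $G^{1/2}HG^{1/2}$. Hence at
most $k$ of the $x_j$ exceed $1$, and
$|1-x_j|\ge\gamma/\|B\|\ge2^{-O(q)}$. For $x_j<1$ we have
\[
0\le f(x_j)=\sum_{i\ge q}\frac{x_j^i}i
\le x_j^q\Big(1+\log\frac1{1-x_j}\Big)\lesssim qx_j^q .
\]
For $x_j>1$, \eqref{xj} gives $-4q\le f(x_j)\lesssim q\le qx_j^q$.
Therefore
\begin{equation}\label{range}
0\le\Phi(W)+4qk\lesssim q\,(T+k).
\end{equation}

Consider a step in which $W$ is not accepted, so that
$T\ge C_0kq^9/32$. Put $\Delta=W'-W$ and $W_t=W+t\Delta$ for
$0\le t\le s$. Define $B_t,G_t,K_t$ accordingly. We have
$(G_tW_t)'=G_t\Delta(I-G_tW_t)$, so the derivative of the sum in $\Phi$
telescopes, and
\[
\frac d{dt}\Phi(W_t)=\tr\big(\Delta(G_tW_t)^{q-1}G_t\big).
\]
At $t=0$ this equals $\langle W'\rangle-T\le-T/2$, by \eqref{F} and
Theorem \ref{onestep}. Let $X=G_t^{1/2}W_tG_t^{1/2}\succeq0$ and
$Y=G_t^{1/2}\Delta G_t^{1/2}$. Differentiating once more gives
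\[
\frac{d^2}{dt^2}\Phi(W_t)=\sum_{i=0}^{q-2}\tr(YX^iYX^{q-2-i})
-\sum_{i=0}^{q-1}\tr(YX^iYX^{q-1-i})\le q\|Y\|^2\tr K_t^{q-2}.
\]
Here we used $0\le\tr(YX^iYX^j)\le\tr(Y^2X^{i+j})$, which follows from
the weighted arithmetic--geometric mean inequality in an eigenbasis of
$X$.

By \eqref{width}, $B_t\succeq(1-2t)B$ and $W_t\preceq W+17q^2tB$. Thus
$\|Y\|\le34q^2$. By the min-max principle, the $j$th eigenvalue of $K_t$
is at most
\[
\frac{x_j+17q^2t}{1-2t}\le\Big(1+\frac1q\Big)\max\{x_j,\tfrac12\}.
\]
Hence $\tr K_t^{q-2}\le4e(T+n2^{-q})\le12T$, and the second derivative is
at most $14000q^5T$. Taylor's formula yields
\[
\Phi(W_s)\le\Phi(W)-\tfrac12sT+7000q^5s^2T\le\Phi(W)-\tfrac14sT .
\]
By \eqref{range}, each such step reduces the nonnegative number
$\Phi+4qk$ by a fraction $\gtrsim s/q$ of its value, and by at least
$s/4$. Its initial value is $O(qn)$. So there are at most
$O((q/s)\log(qn/s))=O(q^7)$ such steps.
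\end{proof}

The remaining modes are treated by a coarse space of dimension $\tO(k)$,
spanned by responses to point loads.

\begin{theorem}\label{solver}
Under the assumptions of Theorem \ref{structure}, in $\tO(kn+k^3)$
operations one can either report correctly that $\ind H>k$, or compute
$\ind H$. In the latter case, each system $Hx=b$ can afterwards be solved
with error at most $\eps|b|$ in $\tO(n+k^2)$ operations. Each of these
computations fails with probability at most $\eps$.
\end{theorem}
\begin{proof}
Let $W$ be returned by Algorithm \ref{scheme}, with the numbers $t_u$ of
Lemma \ref{costs}(a). Select each vertex $u$ independently with
probability $p_u=\min\{1,C_2q^3t_u\}$, for a large constant $C_2$. This
selects $O(kq^{12})$ vertices. Let $V$ be the matrix with the columns
$K^{q/2}e_u/\sqrt{p_u}$ for the selected $u$. Then $\mathbb EVV^T=K^q$.
The terms of $VV^T$ with $p_u<1$ have norm at most $L=1/(C_2q^3)$, and
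the variance is at most $L\|K^q\|\le4L$. Proposition \ref{tools}(v) gives
$\|VV^T-K^q\|\le1/(2q)$.

On the interval in \eqref{xj} we have $1/q\le1-x+x^q\le4$. So, with
$N=I-K$,
\[
P=N+VV^T\quad\text{satisfies}\quad\frac1{2q}I\preceq P\preceq5I .
\]
Each of $K$, $V$ and $V^T$ is applied to a vector by $O(q)$ source
solves, without forming $V$. Therefore $P^{-1}$ is applied in $\tO(n)$
operations by Richardson iteration. We form the coarse matrix
$S=I-V^TP^{-1}V$ column by column, in $\tO(kn)$ operations. Comparing the
two Schur complements of
$\left(\begin{smallmatrix}P&V\\V^T&I\end{smallmatrix}\right)$ shows that
$\ind S=\ind N=\ind H$. The Woodbury formula gives
\begin{gather*}
S^{-1}=I+V^TN^{-1}V,\qquad N^{-1}=P^{-1}+P^{-1}VS^{-1}V^TP^{-1},\\
H^{-1}=G+GW^{1/2}N^{-1}W^{1/2}G .
\end{gather*}
We saw above that $\|N^{-1}\|\le2^{O(q)}$, so $\|S^{-1}\|\le2^{O(q)}$.
Diagonalizing $S$ to accuracy $2^{-O(q)}$ thus gives its index and its
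inverse, in $\tO(k^3)$ operations. The last two formulas then apply
$H^{-1}$ in $\tO(n+k^2)$ operations. Each application is a composition of
$q^{O(1)}$ maps of norm $2^{O(q)}$. So it suffices to perform the source
solves to accuracy $2^{-q^{O(1)}}$, which Lemma \ref{source} does at a
cost $\tO(n)$.
\end{proof}

We come to the main result.

\begin{theorem}\label{eigen}
Let $A,M$ be as in \eqref{pencil}, $1\le k\le n$ and $0<\eps\le\frac12$.
With probability at least $1-\eps$, in
\[
(kn+k^3)\log^{O(1)}(n\kappa/\eps)
\]
operations, one can compute
$\widetilde\Lambda=\diag(\widetilde\lambda_1,\dots,\widetilde\lambda_k)$
and $\widetilde U\in\mathbb R^{n\times k}$ such that
\[
\max_{j\le k}|\widetilde\lambda_j-\lambda_j|\le\eps,\qquad
\|\widetilde U^TM\widetilde U-I\|\le\eps,\qquad
\|A\widetilde U-M\widetilde U\widetilde\Lambda\|\le\eps .
\]
\end{theorem}
\begin{proof}
Here \emph{poly} stands for a fixed power of $n\kappa/\eps$, and $\tO$
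hides powers of its logarithm.

\emph{Separation of the eigenvalues.} Add independent variables, uniform
in $[0,\rho]$ with $\rho=\eps/(10\kappa)$, to the diagonal of $A$. This
preserves the graph and the signs. It changes the eigenvalues and the
final residual by at most $\eps/2$. We keep the notation $A$ and
$\lambda_j$, so that now $0\le\lambda_j\le2\kappa$. If two eigenvalues
are within $g$ of each other, both lie in $[\lambda-g,\lambda+g]$ for
some $\lambda\in g\mathbb Z\cap[0,2\kappa]$. Since $M\preceq I$, the
matrix $A-\lambda M$ then has two eigenvalues in $[-g,g]$. By Proposition
\ref{tools}(vii), this has total probability $O(\kappa gn^2/\rho^2)$. We
may thus assume that all gaps exceed $g=1/\mathrm{poly}$.

Every shift $\sigma'\ge0$ passed to Theorem \ref{solver} below is uniform
in an interval of length $\gtrsim g$. Outside an event of probability
$\eps/\mathrm{poly}$, its distance from the spectrum is at least
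$1/\mathrm{poly}$. Then $H=(A-\sigma'M)/(2+\sigma')$ satisfies \eqref{H}
with $\gamma=1/\mathrm{poly}$.

\emph{Location of $\lambda_k$.} Theorem \ref{solver} decides whether
$\ind(A-\sigma'M)\ge k$, that is, whether $\lambda_k<\sigma'$. We bisect
$[0,2\kappa]$, always at a random point of the middle third, until
$\lambda_k$ is enclosed in an interval of length at most $g/4$. This
gives a number $\sigma\in[\lambda_k+g/4,\lambda_k+g/2]$. Exactly $k$
eigenvalues lie below $\sigma$.

\emph{A filter.} Draw $\xi$ uniformly from $[\frac34,1]$. Put
$d_i=2^{-i}\xi\sigma$ and $\sigma_i=\sigma-d_i\ge0$ for $0\le i\le J$,
where $J$ is the first index with $d_J\le g/2$. Define
\[
\psi(\lambda)=\sum_{i=0}^J\Big(\frac{d_i}{2(\lambda-\sigma_i)}\Big)^{2p},
\qquad\Psi=\psi(M^{-1}A),
\]
where the integer $p$ is a large multiple of $\log(n\kappa/\eps)$. The
intervals $[d_i/2,3d_i/2]$ cover $[g/4,\sigma]$. Hence
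$\psi(\lambda_j)\ge1$ for $j\le k$, while
$0\le\psi(\lambda_j)\le(J+1)4^{-p}$ for $j>k$. Since
$\ind(A-\sigma_iM)\le k$, Theorem \ref{solver} applies $\Psi$ or $\Psi^T$
in $\tO(n+k^2)$ operations, after $\tO(kn+k^3)$ operations of
preparation.

\emph{The Ritz problem.} Let $U$ contain the first $k$ eigenvectors,
$M$-orthonormal, and let $\Lambda=\diag(\lambda_1,\dots,\lambda_k)$. Take
$\Xi$ from Proposition \ref{tools}(vi), applied to the range of $MU$.
Then
\[
\Psi\Xi=U\psi(\Lambda)U^TM\Xi+\mathcal R,\qquad U^TM\mathcal R=0,\qquad
\|\mathcal R\|\le4^{-p}\mathrm{poly},
\]
and the $k$ singular values of $\psi(\Lambda)U^TM\Xi$ are at least
$1/(2\sqrt\kappa)$. Form $\Xi^T\Psi^TM\Psi\Xi$ and $\Xi^T\Psi^TA\Psi\Xi$
column by column. As $\Xi$ is sparse and has $\tO(k)$ columns, this takes
$\tO(kn+k^3)$ operations. Scaling the $k$ leading eigenvectors of the
first matrix gives a matrix $C$, with $\|C\|\le2\sqrt\kappa$, for which
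$Q=\Psi\Xi C$ is $M$-orthonormal.

The part of $Q$ which is $M$-orthogonal to $U$ is $\mathcal RC$. So
$Q=UO+O(4^{-p}\mathrm{poly})$ for an orthogonal matrix $O$ of order $k$.
Diagonalize $Q^TAQ=Z\widetilde\Lambda Z^T$, with the eigenvalues in
increasing order, and compute $\widetilde U=\Psi(\Xi(CZ))$. The
eigenvalue errors and the residual are then at most
$4^{-p}\mathrm{poly}\le\eps/4$. Finally, all matrices involved have norm
at most $2^{\tO(1)}$. It therefore suffices to carry out the solves and
the dense diagonalizations to accuracy $2^{-\tO(1)}$, which costs a
factor $\tO(1)$.
\end{proof}

Let $A$ be the scaled Laplacian of a weighted planar graph and $M=I$.
With $k=2$, the theorem computes the Fiedler value and a Fiedler vector
in $n\log^{O(1)}(n/\eps)$ operations, in the sense stated above.

\section{The application to second order elliptic eigenvalue problems}
We now return to finite elements, and then show why the dimension
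matters.

\subsection{Two dimensions}
Let $V_h$ be the linear finite element space on a conforming
triangulation of a polygon $\Omega\subset\mathbb R^2$, with Dirichlet or
Neumann conditions. Denote its nodes by $x_1,\dots,x_n$ and its nodal
basis by $\phi_i$. Consider the forms
\[
a(u,v)=\int_\Omega\nabla u\cdot\mathcal A\nabla v
+\sum_iu(x_i)v(x_i)\int_\Omega\mathcal V\phi_i,\qquad
b(u,v)=\int_\Omega\varrho uv .
\]
Here $\mathcal A\succeq0$, $\mathcal V\ge0$ and $\varrho$ are bounded and
measurable, and $\inf\varrho>0$. We assume the usual monotonicity
condition
\begin{equation}\label{mono}
a(\phi_i,\phi_j)\le0\quad\text{for }i\ne j .
\end{equation}
It holds for every scalar coefficient $\mathcal A=\alpha I$ on a
non-obtuse mesh, and thus for \eqref{model}. Let $\Theta\ge2$ bound
$\sup\|\mathcal A\|$, $\sup\mathcal V$, $\sup\varrho$, $1/\inf\varrho$,
the diameter of $\Omega$, and the inverse of the smallest height of a
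triangle.

\begin{theorem}\label{fem}
Assume \eqref{mono}, and let the matrices $A$ and $M$ of $a$ and $b$ be
given. Then the $k$ lowest finite element eigenpairs can be computed, in
the sense of Theorem \ref{eigen}, in
$(kn+k^3)\log^{O(1)}(n\Theta/\eps)$ operations.
\end{theorem}
\begin{proof}
The graph of the mesh is planar, $A$ is a positive semidefinite Z-matrix,
and $M\ge0$. The mass matrix of a triangle $\mathcal T$ is at least
$|\mathcal T|\inf\varrho/12$ times the identity. Hence $\|A\|$, $\|M\|$
and $\|M^{-1}\|$ are bounded by powers of $n\Theta$. Rescale and apply
Theorem \ref{eigen}.
\end{proof}

Thus the contrast, the potential and the grading of the mesh may all be
polynomially large in $n$, and the cost remains nearly linear for fixed
$k$. The same proof applies to triangulated surfaces of bounded genus,
since their graphs exclude a fixed minor.

\subsection{Three dimensions}
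On a three-dimensional grid, the source problem and the first eigenpair
are still solved in nearly linear time \cite{ST,AJSS}. For the second
eigenvalue there is an obstruction, already with two layers.

\begin{proposition}\label{hard}
Let $S\in\mathbb R^{d\times d}$ with $\|S\|\le\frac14$, let $m=2d$ and
$0<\eps<1$. In $O(d^2)$ operations one can choose weights in
$[1/\mu,\mu]$, $\mu=O(m^2/\eps)$, on the $m\times m\times2$ grid, such
that its Laplacian $L$ satisfies
\[
\big|\lambda_2(L)-(1-2\|S\|/m)\big|\le\eps .
\]
\end{proposition}
\begin{proof}
The matrix
$S'=\left(\begin{smallmatrix}S&-S\\-S&S\end{smallmatrix}\right)$ has norm
$2\|S\|$, and its row and column sums vanish. Give the vertical edge at
$(i,j)$ the weight $1+S'_{ij}$. Give the weight $\mu$ to the edges along
the rows of the upper layer and along the columns of the lower layer, and
the weight $1/\mu$ to the rest. Then $L=\mu L_0+L_1+\mu^{-1}L_2$, where
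$L_1$ comes from the vertical edges, $\|L_1\|\le\frac52$ and
$\|L_2\|\le4$.

The kernel of $L_0$ consists of the functions which are constant on upper
rows and on lower columns. The other eigenvalues of $L_0$ are at least
$4/m^2$. In the natural orthonormal basis, the compression of $L_1$ to
this kernel is
\[
I-\frac1m\begin{pmatrix}0&\mathbf1\mathbf1^T+S'\\
(\mathbf1\mathbf1^T+S')^T&0\end{pmatrix}.
\]
Its two lowest eigenvalues are $0$ and $1-2\|S\|/m$. Split $f=f_0+f_1$
orthogonally, with $f_0\in\ker L_0$. Then
\[
(\mu L_0+L_1)(f)\ge L_1(f_0)-\tfrac\eps2|f_0|^2
+\big(4\mu/m^2-13/\eps\big)|f_1|^2 .
\]
For $\mu=10m^2/\eps$ the min-max principle gives the assertion.
\end{proof}

So an analogue of Theorem \ref{eigen} for $k=2$ on this grid would
compute the norm of any dense $d\times d$ matrix to accuracy $\eps$ in
$d^2\log^{O(1)}(d/\eps)$ operations. The best bound we know at this
accuracy is that of matrix multiplication \cite{BGKS,Shah}. Proposition
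\ref{hard} is a reduction, not an unconditional lower bound. It shows
that, unless such a fast dense algorithm exists, the theorem holds for a
minor-closed class of graphs exactly when the class is not that of all
graphs.

\section{Concluding remarks}
For monotone discretizations in two dimensions, each of the first
$\sqrt n$ eigenpairs costs a polylogarithmic number of source problems,
with no assumption on coarse meshes or spectral gaps. By Theorem
\ref{solver}, Helmholtz problems with few modes below the frequency are
also solved in nearly linear time, uniformly in the contrast.

The result concerns asymptotic complexity. The powers of the logarithm
are large, we have not tried to reduce them, and the scheme has not been
implemented. The sign condition \eqref{mono} is used throughout the
proof. It remains open whether elements of higher order can be treated
for arbitrary contrast, and whether the term $k^3$ can be removed.

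\end{document}
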